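# The ADHM construction in dimension $4n$.

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

This paper classifies the instantons on $\mathbb H^n$ whose energy in the ball of radius $R$ is $O(R^{4n-4})$. An instanton, also called a hyperholomorphic connection, is a unitary connection whose curvature has type $(1,1)$ for every complex structure given by the quaternions (Definition 1.1). We allow singularities (Definition 1.2).

For $n=1$ the growth condition means finite action, and the classification is the theorem of Atiyah, Drinfeld, Hitchin and Manin [ADHM]. For $n>1$ a smooth non-flat instanton never has finite action, and $R^{4n-4}$ is the slowest possible growth [P].

The equations in dimension $4n$ appear in [W]. Corrigan, Goddard and Kent [CGK] carried over to them the three-term monads of [ADHM]; see also [MS] and [OS]. This leaves the problem of completeness, that is, of finding linear algebra data which give all solutions.

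The closest earlier results known to me concern connections which are smooth on all of $\mathbb HP^n$. They are the vanishing theorem of [NN], and the description by monads under an additional cohomological hypothesis in [KN]. Instantons on $\mathbb H^n$ need not extend in this way. Already the pull-back of a four-dimensional instanton is singular at infinity.

We solve the problem for all $n$ and all ranks (Theorem 2.1). The instantons correspond bijectively to the minimal solutions of a finite system of matrix equations (Definitions 2.1 and 2.2). A solution is a complex with $2n+1$ terms, carrying a positive definite metric and an action of $\mathfrak{sl}(2)$.

All $2n+1$ terms can occur, so the construction of [CGK] is not complete. We determine which smooth instantons it gives (Corollary 8.3). We also show that the instantons of given rank and charge form a finite-dimensional semi-algebraic family (Corollary 8.2).

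The proof first shows that the growth condition is equivalent to algebraicity of the twistor bundle (Theorem 2.2). We then apply the four-dimensional theorem to all quaternionic lines through a point. This gives a new instanton in dimension $4n-4$, and we argue by induction.

Several ideas come from elsewhere. The minimality condition is the support condition for coherent intersection complexes [AB]. Equation (2.3) is a finite-dimensional form of the Kodaira identities of [V, Section 4]. Section 7 uses the formalism of polarized Lefschetz modules, as in [GN].

**Contents.**

1. Instantons and their twistor bundles.
2. The ADHM equations in dimension $4n$.
3. Proof of Theorem 2.2, which identifies Euclidean growth with algebraicity.
4. Minimal complexes and their morphisms.
5. The derived instanton.
6. Every algebraic instanton has a model.
7. Hard Lefschetz and positivity for the model. Proof of Theorem 2.1.
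8. Some consequences.

## 1. Instantons and their twistor bundles.

Let $V=\mathbb H^{n+1}$, a right $\mathbb H$-module. We view it as a complex vector space with an antilinear map $j$, given on each summand by $j(z,w)=(-\bar w,\bar z)$. Put $P=\mathbb P(V)=\mathbb CP^{2n+1}$, and let $\sigma$ be the involution of $P$ induced by $j$. The fibres $C_x$ of $\tau:P\to\mathbb HP^n$ are the **twistor lines**.

Write $\mathbb HP^n=\mathbb H^n\sqcup\mathbb HP^{n-1}$. Put $P_\infty=\tau^{-1}(\mathbb HP^{n-1})=\{z_0=w_0=0\}$ and $Z=P\setminus P_\infty$. Each fibre of $(z_0:w_0):Z\to\mathbb CP^1$ is a copy of $\mathbb H^n$ with one of its induced complex structures.

**Definition 1.1.** An **instanton** on an open subset of $\mathbb HP^n$ is a Hermitian bundle $E$ with a unitary connection whose curvature $F$ pulls back to a $(1,1)$-form on $P$. The holomorphic bundle $\mathcal E=\tau^*E$ is its **twistor bundle**.

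This notion is invariant under $GL(n+1,\mathbb H)$. On $\mathbb H^n$ it means that $F$ is invariant under the unit quaternions. The connection is then Hermitian Yang–Mills, with zero mean curvature, for each induced complex structure [V, Theorem 2.3]. Its restriction to a quaternionic line is anti-self-dual.

We use the Ward correspondence ([W], [MS]). Let $\mathcal E^\dagger$ be the holomorphic bundle whose fibre at $p$ consists of the antilinear functionals on $\mathcal E_{\sigma p}$. The metric gives an isomorphism $\varphi:\mathcal E\to\mathcal E^\dagger$. Conversely, a pair $(\mathcal E,\varphi)$ comes from an instanton if $\mathcal E$ is trivial on each $C_x$ and $\varphi$ induces a positive Hermitian form on $H^0(C_x,\mathcal E)$.

Morphisms of twistor bundles are the same as parallel maps. By polar decomposition, instantons with isomorphic twistor bundles are gauge equivalent.

**Definition 1.2.** A closed set is **small** if its Hausdorff measure in real codimension 4 is locally finite. An **admissible instanton** on $\mathbb H^n$ is an instanton on the complement of a small set, with $F\in L^2_{loc}(\mathbb H^n)$. Two of them are equivalent if they are gauge equivalent outside a small set. An admissible instanton has **Euclidean growth** if
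$$\int_{B_R}|F|^2=O(R^{4n-4})\qquad(R\to\infty).$$
Here $|F|^2=\sum_{a<b}\operatorname{tr}(F_{ab}F_{ab}^*)$.

Holomorphic functions extend across small sets [Sh]. A reflexive sheaf is locally the kernel of a map of free sheaves, so morphisms of reflexive sheaves extend too. In particular, reflexive extensions are unique. We use this fact and GAGA without further mention.

We need three known theorems.

**Theorem 1.1** (Bando–Siu, [BS, Theorem 2]). Let $(\mathcal E,h)$ be a Hermitian holomorphic bundle on the complement of a small set in a Kähler manifold, with locally square integrable curvature. Then $\mathcal E$ extends to a reflexive sheaf. If $h$ is Hermitian Yang–Mills, it extends to a smooth metric wherever this sheaf is locally free.

**Theorem 1.2** (Siu, [Si]). Let $G\subset\mathbb C^m$ be a domain, $D\subset\mathbb C^2$ a bidisc centred at 0, and $\mathcal F$ a reflexive coherent sheaf on $G\times(D\setminus0)$. Suppose that $\mathcal F|_{\{t\}\times(D\setminus0)}$ extends coherently to $D$ for all $t$ in a set of positive measure. Then $\mathcal F$ extends to a reflexive coherent sheaf on $G\times D$.

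For the third theorem, let $W$ be a Hermitian space of dimension $r$. Consider quadruples $\Phi=(B_1,B_2,\gamma,\delta)$, where $B_i\in\operatorname{End}\mathbb C^k$, $\gamma:W\to\mathbb C^k$ and $\delta:\mathbb C^k\to W$. Put
$$\mathbb C^k\xrightarrow{\ \alpha\ }\mathbb C^k\oplus\mathbb C^k\oplus W\xrightarrow{\ \beta\ }\mathbb C^k,\qquad \alpha=\begin{pmatrix}B_1-z\\B_2-w\\ \delta\end{pmatrix},\quad \beta=(w-B_2,\ B_1-z,\ \gamma).\tag{1.1}$$
Then $\beta\alpha=[B_1,B_2]+\gamma\delta$. Call $\Phi$ **regular** if $\beta\alpha=0$ and, for all $(z,w)$, the map $\alpha$ is injective and $\beta$ is surjective. Put $\Phi^\star=(-B_2^*,B_1^*,-\delta^*,\gamma^*)$.

**Theorem 1.3** ([ADHM], [D1]; see also [N, Chapter 2]).

a) The group $GL_k$ acts freely on the regular quadruples. The quotient $M$ is the fine moduli space of bundles on $\mathbb CP^2=\{(u:z:w)\}$ which have $c_2=k$ and are identified with $W\otimes\mathcal O$ on the line $u=0$. The universal bundle is the cohomology of (1.1) for $u\Phi$.

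b) Let $n=1$, and write vectors of $V$ as $(sv+tjv,z,w)$. Let $E$ be an instanton on $\mathbb HP^1$ whose fibre at the point $s=t=0$ is $W$. Then there is a $\Phi$ such that $s\Phi+t\Phi^\star$ is regular for $(s,t)\ne0$, and $\mathcal E$ is the cohomology of (1.1) for $s\Phi+t\Phi^\star$. This identification respects $W$. The metric of $E$ is induced by the standard metric of the middle term.

**Proposition 1.1.** The twistor bundle of an admissible instanton extends to a reflexive sheaf $\mathcal E$ on $Z$. Its singular set is $\tau^{-1}(S)$, where $S$ is complex analytic of codimension at least 3 for each induced complex structure. The instanton extends smoothly to $\mathbb H^n\setminus S$.

**Proof:** The sheaf exists by Theorem 1.1, applied locally on $Z$. Suppose that it is locally free at one point $p\in C_x$. Apply Theorem 1.1 on the fibre of $Z\to\mathbb CP^1$ through $p$. The metric extends smoothly near $x$, and hence so does the instanton. The twistor bundle of this extension equals $\mathcal E$ near $C_x$, by uniqueness.

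Thus the singular set is a union of twistor lines. It has codimension at least 3 because $\mathcal E$ is reflexive. ∎

## 2. The ADHM equations in dimension $4n$.

A **module** is a finite-dimensional graded complex vector space $K=\bigoplus_{i=-n}^nK^i$ with operators $d(v):K^i\to K^{i+1}$, complex linear in $v\in V$, such that
$$d(v)^2=0.\tag{2.1}$$
All the $d(v)$ anticommute. A module defines a complex on $P$,
$$\mathcal L(K):\quad K^{-n}\otimes\mathcal O(-n)\to\dots\to K^0\otimes\mathcal O\to\dots\to K^n\otimes\mathcal O(n).$$
Let $\Sigma_i(K)\subset P$ be the closed subvariety where $H^i(K,d(v))\neq0$, and put $\Sigma(K)=\bigcup_{i\ne0}\Sigma_i(K)$.

Let $H$ act on $K^i$ as multiplication by $i$. For an orthonormal $\mathbb H$-basis $e_0,\dots,e_n$ of $V$, put
$$N(v)=d(v)d(jv),\qquad L=N(e_0)+\dots+N(e_n).$$
The operator $L$ commutes with all $d(v)$. It does not depend on the basis, since $\sum e_m\wedge je_m$ is $Sp(n+1)$-invariant.

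**Definition 2.1.** An **ADHM datum** is a module with a positive definite Hermitian metric, for which the $K^i$ are orthogonal and
$$[L,L^*]=H,\tag{2.2}$$
$$[L^*,d(v)]=d(jv)^*\quad\text{for all }v\in V.\tag{2.3}$$

We denote anticommutators by braces, and put $\Delta_v=\{d(v),d(v)^*\}$.

**Lemma 2.1.** We have $\{d(v),d(jv)^*\}=0$ and $\Delta_{jv}=\Delta_v$. The operator $\Delta_v$ commutes with $L$ and $L^*$. This remains true if $L$ is replaced by any operator which commutes with all $d(v)$ and satisfies (2.2) and (2.3).

**Proof:** Take the commutator of $L^*$ with $\{d(u),d(v)\}=0$. This gives
$$\{d(ju)^*,d(v)\}+\{d(u),d(jv)^*\}=0.$$
The first two claims are the cases $u=v$ and $u=jv$. Next,
$$[L,d(v)^*]=-[L,[L^*,d(jv)]]=-d(jv),$$
and this anticommutes with $d(v)$. So $\Delta_v$ commutes with $L$, and therefore with $L^*$. ∎

It follows that $\Delta_{av+bjv}=(|a|^2+|b|^2)\Delta_v$. Hence the space
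$$E_x=\ker\Delta_v\cong H^*(K,d(v))$$
depends only on $x=\tau[v]$.

**Proposition 2.1.** For an ADHM datum, $\Sigma(K)$ is a union of twistor lines and has codimension at least 2. Outside its image the spaces $E_x$ form a subbundle of the trivial bundle $K^0$. With the connection given by orthogonal projection, this subbundle is an instanton $E(K)$. Its twistor bundle is $\mathcal H^0(\mathcal L(K))$.

**Proof:** The set $\Sigma(K)$ is a union of twistor lines by Lemma 2.1.

Work on the dense open set where the cohomology has constant dimension. There a cocycle extends to a local holomorphic family $s(v)$ with $d(v)s(v)=0$. Differentiating in the direction $u$, we see that $d(u)s$ is a coboundary. So $L$ acts by zero on cohomology. Since $E_x$ is an $\mathfrak{sl}(2)$-module, it lies in degree 0.

Thus $\Sigma(K)\neq P$. A hypersurface meets every twistor line, so $\Sigma(K)$ contains no hypersurface.

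Outside $\Sigma(K)$ we have $\tau^*E=\mathcal H^0(\mathcal L(K))$ as smooth bundles. A local holomorphic section of the latter is represented by a holomorphic function $s+d(v)a$, where $s$ is a smooth section of $\tau^*E$. Then $\bar\partial s=-d(v)\bar\partial a$, which is orthogonal to $\tau^*E$. Hence the pulled back connection is compatible with the holomorphic structure. Being unitary, it has curvature of type $(1,1)$. ∎

**Definition 2.2.** A module is **minimal** if, for each $i\neq0$, the set $\Sigma_i(K)$ is empty or has codimension at least $2|i|+2$.

For $n=1$ this is the usual non-degeneracy condition of [ADHM]. The following theorem is our main result. Its proof is completed in Section 7.

**Theorem 2.1.** For every ADHM datum $K$, the instanton $E(K)$ is admissible and has Euclidean growth. The map $K\mapsto E(K)$ is a bijection from minimal ADHM data, up to unitary isomorphism, to admissible instantons on $\mathbb H^n$ of Euclidean growth, up to equivalence. For minimal $K$, the singular set of $E(K)$ is exactly $\tau(\Sigma(K))\cap\mathbb H^n$.

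**Definition 2.3.** An instanton is **algebraic** if it is defined outside a closed semi-algebraic subset of $\mathbb HP^n$ of codimension at least 4, and its twistor bundle is the restriction of a reflexive coherent sheaf $\mathcal E$ on $P$. We call $\mathcal E$ its **twistor sheaf**, and $k=c_2(\mathcal E)$ its **charge**.

The next theorem is proved in Section 3.

**Theorem 2.2.**

a) An algebraic instanton is admissible on $\mathbb H^n$ and has Euclidean growth. Its action on almost every quaternionic line is $8\pi^2k$. The singular set $\Sigma$ of $\mathcal E$ is a union of twistor lines and has codimension at least 4. The instanton extends smoothly to $\mathbb HP^n\setminus\tau(\Sigma)$.

b) An admissible instanton of Euclidean growth is algebraic.

## 3. Proof of Theorem 2.2, which identifies Euclidean growth with algebraicity.

**Lemma 3.1.** An algebraic instanton on $\mathbb HP^1$ extends smoothly to all of $\mathbb HP^1$.

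**Proof:** The instanton is defined outside a finite set. Choose an affine chart centred at one of the missing points. The sheaf $\mathcal E$ has finitely many singular points, so it is locally free at some $p\in C_0$. On the fibre $\mathbb C^2$ through $p$, choose an algebraic frame of $\mathcal E$ near $p$. In this frame the metric is a Hermitian Yang–Mills matrix $h$ on a punctured closed ball.

The function $h$ is semi-algebraic. Indeed, to compute it at $q$, one transports a vector from $q$ to $\sigma q$ along the line joining them, and applies $\varphi$. Transport along the lines on which $\mathcal E$ is trivial is algebraic in the two points, by base change. The map $\varphi$ extends to $P$, so it is algebraic as well. A semi-algebraic function of one variable has polynomial growth, so for some $c$ and $m$,
$$\|h(q)\|+\|h(q)^{-1}\|\le c\,|q|^{-m}.$$

The Dirichlet problem for the Hermitian Yang–Mills equation on a ball has a smooth solution [D2]. Let $h_1$ be the solution with the same boundary values as $h$. The functions $\log\operatorname{tr}(h_1^{-1}h)$ and $\log\operatorname{tr}(h^{-1}h_1)$ are subharmonic on the punctured ball [S, Lemma 3.1]. They are $O(|\log|q||)$ near 0. On the boundary they equal $\log r$, where $r$ is the rank.

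Subtract $\varepsilon|q|^{-2}$, apply the maximum principle, and let $\varepsilon\to0$. We find that both traces are at most $r$. So the eigenvalues $\lambda_a>0$ of $h_1^{-1}h$ satisfy $\sum(\lambda_a+\lambda_a^{-1})\le2r$. This forces $h=h_1$. ∎

**Proof of Theorem 2.2 a):** The $j$-invariant subspaces are the real points of the Grassmannian $Gr(4,V)$. A non-empty Zariski open set therefore contains almost all of them. Hence for almost every quaternionic line $\ell$, the restriction of $\mathcal E$ to $\tau^{-1}(\ell)=\mathbb CP^3$ is reflexive with $c_2=k$. Also, almost every $\ell$ meets the exceptional semi-algebraic set in finitely many points.

By Lemma 3.1 this restriction is the twistor bundle of a smooth instanton on $\ell$, whose action is $8\pi^2k$. In particular $\Sigma$ misses a $\mathbb CP^3$, so it has codimension at least 4.

The invariant 2-forms on $\mathbb H^n$ form the irreducible adjoint representation of $Sp(n)$. So the average of $|F|_\ell|^2$ over the lines through a point is $c_n|F|^2$, with $c_n>0$. Integrating over the affine lines which meet $B_R$, we get
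$$c_n\int_{B_R}|F|^2\le8\pi^2k\cdot\operatorname{vol}(B_1^{4n-4})\,R^{4n-4}.$$
This proves admissibility and Euclidean growth. The remaining claims follow from Proposition 1.1, applied in every affine chart. ∎

**Proof of Theorem 2.2 b):** Let $S$ and $\mathcal E$ be as in Proposition 1.1. If $n=1$, then $S$ is empty, and the claim follows from Uhlenbeck's theorem [U]: a finite action instanton on a punctured 4-ball extends over the puncture. Assume that $n\ge2$.

Put $T(\xi,\eta)=\langle\iota_\xi F,\iota_\eta F\rangle$ and $U=\frac12|F|^2g-T$. The tensor $T$ is non-negative, is invariant under the unit quaternions, and has trace $2|F|^2$. Its eigenvalues occur in fours, so $U\geq0$. By the Yang–Mills equation, $U$ is divergence free outside $S$.

Fix an induced complex structure $I$. The Hodge dual of $U(I\cdot,\cdot)$ is a closed positive current outside the analytic set $S$, and it has locally finite mass. By the Skoda–El Mir theorem [De, Chapter III], its extension by zero is closed. Therefore $\int\langle U,\operatorname{Hess}f\rangle=0$ for every test function $f$.

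Let $\rho=|x|$. Take a radial $f$ with $f'=\rho^{5-4n}\chi(\rho)$, where $\chi\geq0$ is a cut-off function supported in $[1,2R]$ and equal to 1 on $[2,R]$. We obtain
$$(4n-4)\int\rho^{4-4n}\chi\,|\iota_{\partial_\rho}F|^2=-\int\rho^{5-4n}\chi'\,U(\partial_\rho,\partial_\rho).$$
We may assume that $|\chi'|\le c/\rho$. Euclidean growth then bounds the right side independently of $R$. Hence
$$\int_{\rho\ge2}\rho^{4-4n}|\iota_{\partial_\rho}F|^2<\infty.$$

Up to a constant, this integral is the average of $\int_{\ell\cap\{\rho\ge2\}}|\iota_{\partial_\rho}F|^2$ over the quaternionic lines $\ell$ through 0. Anti-self-duality gives $|F|_\ell|^2\le2|\iota_{\partial_\rho}F|^2$. Almost every $\ell$ misses $S\setminus\{0\}$, since $\dim_{\mathbb R}S<4n-4$. By [U], the instanton on almost every $\ell$ extends over the point at infinity.

Projection from $C_0$ makes $P\setminus C_0$ a vector bundle of rank 2 over $P_\infty$, with zero section $P_\infty$. Its fibre over $p$ lies in $\tau^{-1}(\ell)$, where $\ell$ joins 0 to $\tau(p)$. So $\mathcal E$ extends over the origin in almost every fibre. By Theorem 1.2 it extends over each affine chart of $P_\infty$, and these extensions glue. Finally, $S\cup\mathbb HP^{n-1}$ is semi-algebraic, since $\mathcal E$ is now algebraic. ∎

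## 4. Minimal complexes and their morphisms.

Definition 2.2 makes sense for any bounded complex of vector bundles on a smooth variety. It is preserved by duality and by twisting with a line bundle.

**Lemma 4.1.** Let $\mathcal M_1$ and $\mathcal M_2$ be minimal complexes on a smooth variety $X$. Let $Y\subset X$ be closed, of codimension at least 2. Then restriction to $X\setminus Y$ is bijective on $\operatorname{Hom}(\mathcal M_1,\mathcal M_2)$ in the derived category.

**Proof:** Put $\mathcal M=\mathcal M_1^\vee\otimes\mathcal M_2$. Let $y\in Y$ be a scheme point, of codimension $c\ge2$ in $X$. The fibres of $\mathcal M_1$ and $\mathcal M_2$ at $y$ have cohomology only in degrees $|i|\le(c-2)/2$. So $\mathcal M_y$ is quasi-isomorphic to a complex of free $\mathcal O_y$-modules in degrees $\ge2-c$.

The local cohomology of $\mathcal O_y$ is concentrated in degree $c$. Hence $H^q_{\{y\}}(\mathcal M_y)=0$ for $q<2$. Filtering supports by codimension, we get $H^q_Y(X,\mathcal M)=0$ for $q<2$, which proves the lemma. ∎

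**Definition 4.1.** A **model** of a reflexive sheaf $\mathcal E$ on $P$ is a minimal module $K$, together with an isomorphism $\mathcal H^0(\mathcal L(K))\cong\mathcal E$ outside a subvariety of codimension at least 2.

**Proposition 4.1.** Let $K_1$ and $K_2$ be models of $\mathcal E_1$ and $\mathcal E_2$.

a) For $t\geq0$, the morphisms $\mathcal E_1\to\mathcal E_2(t)$ correspond bijectively to homotopy classes of chain maps $\mathcal L(K_1)\to\mathcal L(K_2)(t)$.

b) The morphisms $\mathcal E_1\to\mathcal E_2$ correspond bijectively to module maps $K_1\to K_2$. In particular, a model is unique.

c) $\Sigma(K_1)$ is the singular set of $\mathcal E_1$.

**Proof:** By Lemma 4.1, morphisms of the sheaves are the same as morphisms of the complexes in the derived category. For $|a|,|b|\le n$, the bundle $\mathcal O(b+t-a)$ has no higher cohomology on $\mathbb CP^{2n+1}$. So these morphisms are homotopy classes of chain maps. If $t=0$, the chain maps are constant and there are no non-zero homotopies. This proves a) and b).

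Outside $\Sigma(K_1)$ the sheaf $\mathcal H^0(\mathcal L(K_1))$ is locally free, so it equals $\mathcal E_1$. Conversely, on the open set where $\mathcal E_1$ is locally free, it is itself a minimal complex. By Lemma 4.1 it is isomorphic there to $\mathcal L(K_1)$. ∎

## 5. The derived instanton.

Let $E$ be an algebraic instanton of charge $k$ on $\mathbb HP^n$, with $n\geq1$. Let $\Sigma$ be the singular set of its twistor sheaf. Choose an orthonormal basis of $V$ such that the twistor line $C$ of $e=e_n$ misses $\Sigma$. Let $W$ be the fibre of $E$ at $\tau(C)$, so that $\mathcal E|_C=W\otimes\mathcal O$.

Write $V=V'\oplus e\mathbb H$ and $v=(v',z,w)$. Let $\pi:P\setminus C\to P'=\mathbb P(V')$ be the projection, and put $\Omega=P'\setminus\pi(\Sigma)$. By Theorem 2.2, the closed set $\pi(\Sigma)$ is a union of twistor lines and has codimension at least 2.

**Proposition 5.1.** There are an algebraic instanton $E'$ of rank $k$ on $\mathbb HP^{n-1}$, and morphisms
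$$B_1,B_2:\mathcal E'\to\mathcal E'(1),\qquad\gamma:W\otimes\mathcal O\to\mathcal E'(1),\qquad\delta:\mathcal E'\to W\otimes\mathcal O(1),$$
with the following properties. On $\Omega$ the sheaf $\mathcal E'$ is locally free, and these morphisms form a regular quadruple at each point. On $\pi^{-1}(\Omega)$ the bundle $\mathcal E$ is the cohomology of
$$(\pi^*\mathcal E')(-1)\xrightarrow{\ \alpha\ }\pi^*\mathcal E'\oplus\pi^*\mathcal E'\oplus W\xrightarrow{\ \beta\ }(\pi^*\mathcal E')(1),$$
where $\alpha$ and $\beta$ are given by (1.1).

**Proof:** Let $\widetilde\Omega\subset V'\setminus0$ be the cone over $\Omega$. For $v'\in\widetilde\Omega$, pull back $\mathcal E$ by the map $(u:z:w)\mapsto[uv',z,w]$. This is an algebraic family of framed bundles on $\mathbb CP^2$. By Theorem 1.3 a), it is classified by a morphism $m:\widetilde\Omega\to M$. We have $m(tv')=t\cdot m(v')$, where $t$ multiplies all four members of a quadruple.

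The pairs $(v',\Phi)$ with $[\Phi]=m(v')$ form a principal $GL_k$-bundle over $\widetilde\Omega$. The group $\mathbb C^*$ acts on it by $(v',\Phi)\mapsto(tv',t\Phi)$, so it descends to $\Omega$. Let $\mathcal E'$ be the associated vector bundle of rank $k$. The tautological quadruple gives the required morphisms and the monad on $\Omega$. Extend $\mathcal E'$ to a reflexive sheaf on $P'$. The morphisms extend with it.

It remains to show that $\mathcal E'|_\Omega$ is the twistor bundle of an instanton. Let $v'\in\widetilde\Omega$. The $\mathbb CP^3$ spanned by $v'$, $jv'$ and $C$ misses $\Sigma$. By Theorem 1.3 b), there is a $\Phi$ with
$$m(sv'+tjv')=[s\Phi+t\Phi^\star].\tag{5.1}$$
In particular $m(jv')=m(v')^\star$. So $(v',\Phi)\mapsto(jv',\Phi^\star)$ defines an antiholomorphic involution of the principal bundle over $\Omega$. It intertwines $g$ with $(g^*)^{-1}$, and hence gives an isomorphism $\varphi':\mathcal E'\to\mathcal E'^\dagger$.

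By (5.1), the principal bundle has a section over the twistor line of $v'$, and this section is invariant under the involution. Thus $\mathcal E'$ is trivial on this line, and $\varphi'$ induces the standard Hermitian form on $\mathbb C^k$. The Ward correspondence finishes the proof. ∎

We call $E'$ the **derived instanton** of $E$. It is first constructed only outside a set of real codimension 4. Theorem 2.2 a) applies to it all the same, and this is what allows us to repeat the construction.

## 6. Every algebraic instanton has a model.

**Theorem 6.1.** The twistor sheaf of an algebraic instanton has a model.

**Proof:** We use induction on $n$. An instanton on the point $\mathbb HP^0$ is a Hermitian space. Placed in degree 0, it is its own model.

Let $n\ge1$, and let $(K',d')$ be the model of $\mathcal E'$. Regard $W$ as a module in degree 0. By Proposition 4.1 a), the morphisms $B_1,B_2,\gamma,\delta$ lift to chain maps. Their entries are linear forms in $v'$. By the same proposition, the chain map $[B_1,B_2]+\gamma\delta$ is homotopic to zero:
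$$[B_1,B_2]+\gamma\delta=d'\eta+\eta d'.$$
The homotopy maps $K'^i\otimes\mathcal O(i)$ to $K'^{i-1}\otimes\mathcal O(i+1)$. So its entries are linear forms in $v'$ too.

Put $K=\mathsf A\oplus\mathsf B\oplus\mathsf C$, where
$$\mathsf A^i=K'^{i+1},\qquad\mathsf B^i=(K'\oplus K'\oplus W)^i,\qquad\mathsf C^i=K'^{i-1}.\tag{6.1}$$
This space lies in degrees $|i|\le n$. With $\alpha$ and $\beta$ as in (1.1), put
$$d(v',z,w)=\begin{pmatrix}-d'&0&0\\ \alpha&d'&0\\ \eta&\beta&-d'\end{pmatrix}.\tag{6.2}$$
This operator is linear in $v$. Its square is zero, because $\alpha$ and $\beta$ are chain maps and $\beta\alpha=d'\eta+\eta d'$. So $K$ is a module.

We check minimality. If $v'=0$, the complex is the direct sum of $W$ and copies of the Koszul complex of $(z,w)\neq0$. Its cohomology is $W$, in degree 0.

Let $v'\neq0$, and put $H^q=H^q(K',d'(v'))$. The triangular form (6.2) gives a spectral sequence converging to $H^*(K,d(v))$. The $q$-th row of its first page is
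$$H^q\to H^q\oplus H^q\oplus W^q\to H^q,$$
in total degrees $q-1$, $q$, $q+1$.

For $q\ne0$ this row is the Koszul complex of the commuting operators $B_1-z$ and $B_2-w$. It is exact unless $[v']\in\Sigma_q(K')$ and $z,w$ are eigenvalues of $B_1,B_2$. The set of such points has finite fibres over $\Sigma_q(K')$. Its codimension in $P$ is therefore at least $2|q|+4$. The row contributes only to degrees $|i|\le|q|+1$, so this is the required bound.

For $q=0$ the row contributes to degrees $\pm1$ only where $\alpha$ is not injective or $\beta$ is not surjective. Then $z,w$ are again eigenvalues of $B_1,B_2$. Moreover $[v']\notin\Omega$, by regularity. The set of such points has codimension at least 4 in $P$. Hence $K$ is minimal.

Over $\Omega$ only the row $q=0$ is present, by Proposition 4.1 c). By Proposition 5.1, $\mathcal H^0(\mathcal L(K))\cong\mathcal E$ on $\pi^{-1}(\Omega)$. The complement of this set has codimension at least 2. ∎

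## 7. Hard Lefschetz and positivity for the model. Proof of Theorem 2.1.

It remains to put a metric on the model. Our sesquilinear forms are linear in the first argument. Call such a form on a module **invariant** if it pairs $K^i$ only with $K^{-i}$ and
$$(d(v)a,b)=(-1)^i(a,d(jv)b)\qquad\text{for }a\in K^i.\tag{7.1}$$

**Lemma 7.1.** The model $K$ of an algebraic instanton has a unique invariant form which induces $\varphi$ on cohomology. This form is Hermitian and non-degenerate.

**Proof:** Let $K^\dagger$ be the graded antidual of $K$, with the differential dictated by (7.1). Its cohomology at $v$ is antidual to that of $K$ at $jv$. So it is a model of $\mathcal E^\dagger$. Invariant forms are module maps $K\to K^\dagger$, and Proposition 4.1 b) gives existence, uniqueness and non-degeneracy.

Since $j^2=-1$, the form $\overline{(b,a)}$ also satisfies (7.1). It induces the same $\varphi$, so it equals $(a,b)$. ∎

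By (7.1), each $N(v)$ is self-adjoint for this form.

Consider any graded space with a Hermitian form which pairs opposite degrees. Let $Q$ be a self-adjoint operator of degree 2, such that $Q^i:K^{-i}\to K^i$ is bijective for all $i\geq0$. There is a unique operator $\Lambda$ of degree $-2$ with $[Q,\Lambda]=H$. It is self-adjoint, by uniqueness. Put
$$\mathsf w=e^Qe^{-\Lambda}e^Q,\qquad\varepsilon_i=(-1)^{i(i+1)/2}.$$

**Definition 7.1.** Such an operator $Q$ is a **polarization** if, for each $i$, the Hermitian form $\langle a,b\rangle=\varepsilon_i(a,\mathsf wb)$ is positive definite on $K^i$.

This condition is open in the pair consisting of the form and the self-adjoint operator. It is preserved when $Q$ is multiplied by a positive number.

**Lemma 7.2.** Let $K$ be a module with an invariant Hermitian form. Let $Q$ be a polarization which commutes with all $d(v)$.

a) For the metric $\langle\cdot,\cdot\rangle$, we have $Q^*=\Lambda$ and $[\Lambda,d(v)]=d(jv)^*$.

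b) For $v\in V$ and $t\geq0$, the operator $Q+tN(v)$ is a polarization.

**Proof:** a) We have $\mathsf w^{-1}Q\mathsf w=-\Lambda$. For the adjoint action of $\mathfrak{sl}(2)$, the operator $d(v)$ is a highest vector of weight 1. So $\mathsf w^{-1}d(v)\mathsf w=[\Lambda,d(v)]$.

Note that $\varepsilon_{i+2}=-\varepsilon_i$ and $\varepsilon_{i+1}=(-1)^{i+1}\varepsilon_i$. For $a\in K^i$ we obtain
$$\langle Qa,b\rangle=\varepsilon_{i+2}(a,Q\mathsf wb)=\langle a,\Lambda b\rangle,$$
$$\langle d(v)a,b\rangle=-\varepsilon_i(a,d(jv)\mathsf wb)=-\langle a,[\Lambda,d(jv)]b\rangle.$$
Replacing $v$ by $jv$ in the second formula gives the claim.

b) Put $\theta_1=d(v)$, $\theta_2=d(jv)$, $N=\theta_1\theta_2$ and $\Delta=\Delta_v$. By a) and Lemma 2.1, the eigenspaces of $\Delta$ are stable under $Q$, $\Lambda$, $\theta_1$ and $\theta_2$. They are orthogonal for both forms. So we may assume that $\Delta$ is a scalar $\lambda\geq0$. If $\lambda=0$, then $N=0$ and there is nothing to prove.

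Let $\lambda>0$, and put
$$X=[N,\Lambda]=\theta_1\theta_1^*-\theta_2^*\theta_2.$$
This operator has degree 0 and is skew-adjoint for $(\cdot,\cdot)$. Lemma 2.1 gives $[X,\theta_a]=\lambda\theta_a$, so $[X,N]=2\lambda N$. The Jacobi identity gives $[X,Q]=2N$. Hence
$$e^{sX}Qe^{-sX}=Q+\frac{e^{2s\lambda}-1}{\lambda}N.$$
Thus $Q+tN$ is conjugate to $Q$ by a graded isometry. ∎

**Theorem 7.1.** The operator $L$ is a polarization of the model of every algebraic instanton.

**Proof:** We use induction on $n$. The case $n=0$ is clear. Take the model (6.1), (6.2). Put
$$\theta_1=d(e),\qquad\theta_2=d(je),\qquad N=\theta_1\theta_2,\qquad L'=L-N.$$
By (6.2), $N$ maps $\mathsf A$ isomorphically onto $\mathsf C$, and it kills $\mathsf B\oplus\mathsf C$. Also $\mathsf B=\theta_1\mathsf A\oplus\theta_2\mathsf A\oplus W$, and both $\theta_1$ and $\theta_2$ kill $W$.

*Step 1: the induced form on $K'$.* Identify $K'$ with $\mathsf A=K/\ker N$, shifting the degree by one. For $a\in K'^i$ and $b\in K'^{-i}$, put
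$$(a,b)'=(-1)^i(Na,b)=(\theta_1a,\theta_1b)=(\theta_2a,\theta_2b).\tag{7.2}$$
The equalities follow from (7.1). Since $N$ commutes with $d(v')$, this is an invariant Hermitian form on $K'$. We claim that it induces a positive form on $H^0(C_y,\mathcal E')$, for every twistor line $C_y\subset\Omega$.

Let $V_y\subset V$ be the four-dimensional subspace which corresponds to the span of $C_y$ and $C$. Let $K_y$ be the three-term module given by Theorem 1.3 b) for the restriction of $E$ to the corresponding quaternionic line. In it $\beta(v)=\alpha(jv)^*$. So its form from Lemma 7.1 is the standard positive metric on $K_y^0$.

By [BGG], the functor $\mathcal L$ is an equivalence from finite-dimensional graded modules over the exterior algebra of $V_y$, modulo maps which factor through free modules, to the bounded derived category of $\mathbb P(V_y)$. Hence there is a map $\iota:K_y\to K$ of modules over this algebra, which induces the identity of $\mathcal E|_{\mathbb P(V_y)}$. It is invertible modulo free modules. By the uniqueness in Lemma 7.1, it preserves the forms.

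Fix $[v']\in C_y$. The functor $M\mapsto H^{-1}(M/\ker N,d(v'))$ vanishes on free modules. So $\iota$ induces an isomorphism
$$K_y^{-1}\cong H^0(K',d'(v'))=\mathcal E'_{[v']}.$$
For $0\neq a\in K_y^{-1}$, we have $(\iota a,\iota a)'=(\theta_1a,\theta_1a)>0$. This proves the claim.

Thus $(\cdot,\cdot)'$ is the form of Lemma 7.1 for an algebraic instanton with twistor sheaf $\mathcal E'$. By induction, the operator $L_{K'}=\sum_{m<n}d'(e_m)d'(je_m)$ is a polarization for it.

*Step 2: the operator $L'+tN$ for large $t$.* Let $g_t$ multiply $\mathsf A,\mathsf B,\mathsf C$ by $t^{1/2},1,t^{-1/2}$. By (6.2), as $t\to\infty$,
$$g_t(L'+tN)g_t^{-1}\longrightarrow Q=L_{K'}+N.$$
Here $L_{K'}$ acts on each of the four copies of $K'$, and by zero on $W$.

The subspace $\mathsf C=\operatorname{im}N$ is orthogonal to $\mathsf B\oplus\mathsf C=\ker N$. So the forms $(g_t^{-1}\cdot,g_t^{-1}\cdot)$ also converge. The limit keeps the pairing of $\mathsf B$ with itself and the pairing of $\mathsf A$ with $\mathsf C$. Its other blocks are zero. By openness, it is enough to show that $Q$ is a polarization for this limit form.

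By (7.1), the $Q$-stable subspaces $\theta_1\mathsf A$, $\theta_2\mathsf A$, $W$ and $\mathsf A\oplus\mathsf C$ are mutually orthogonal. By (7.2), the first two are copies of the polarized space $K'$. On $W$ the form is the metric of $E$ at $\tau(C)$, so it is positive.

As an $\mathfrak{sl}(2)$-module, $\mathsf A\oplus\mathsf C$ is the tensor product of $K'$ with the two-dimensional representation. Let $\mathsf w'$ be the operator $\mathsf w$ of $K'$. For $a\in K'^i\subset\mathsf A$, we have $\mathsf wa=N\mathsf w'a$ and $\mathsf wNa=-\mathsf w'a$. By (7.2),
$$\varepsilon_{i-1}(a,\mathsf wa)=\varepsilon_{i+1}(Na,\mathsf wNa)=\varepsilon_i(a,\mathsf w'a)'.$$
This is positive for $a\ne0$. The cross terms between $\mathsf A$ and $\mathsf C$ in $\langle\cdot,\cdot\rangle$ vanish, because $\mathsf w$ exchanges these two isotropic subspaces. Hence $Q$ is a polarization.

*Step 3: the operator $L$.* By Step 2, $L'+tN$ is a polarization for some $t>1$. We have
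$$tL=(L'+tN)+(t-1)\sum_{m<n}N(e_m).$$
Applying Lemma 7.2 b) $n$ times, we find that $L$ is a polarization. ∎

**Proof of Theorem 2.1:** By Proposition 2.1, each $E(K)$ is algebraic. By Theorem 2.2 a), it is admissible and has Euclidean growth.

Conversely, an admissible instanton $E$ of Euclidean growth is algebraic, by Theorem 2.2 b). By Theorem 6.1, its twistor sheaf has a model $K$. Theorem 7.1 and Lemma 7.2 a) give a metric on $K$ which satisfies (2.2) and (2.3). The instantons $E(K)$ and $E$ have the same twistor sheaf, so they are equivalent.

Suppose that two minimal ADHM data give equivalent instantons. By Proposition 4.1 b), there is a module isomorphism $g$ between them. It commutes with $L$ and $H$, hence with $L^*$, and by (2.3) with all $d(v)^*$. So $g(g^*g)^{-1/2}$ is a unitary isomorphism.

The claim about singular sets follows from Propositions 1.1 and 4.1 c). ∎

## 8. Some consequences.

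In this section $E$ is an admissible instanton on $\mathbb H^n$ of Euclidean growth, and $K$ is its minimal ADHM datum.

**Corollary 8.1.** The connection of $E$ is induced by an orthogonal projector whose entries are rational functions on $\mathbb H^n$. Its singular set is a finite union of affine quaternionic subspaces, of quaternionic codimension at least 2.

**Proof:** The entries of $\Delta_v$ are polynomials in the real coordinates of $x$. So the projector onto its kernel is rational.

The singular set is algebraic for each induced complex structure, and has complex codimension at least 4. Its smooth part is therefore a quaternionic submanifold. Such submanifolds are totally geodesic [G]. Hence each irreducible component is an affine subspace. ∎

**Corollary 8.2.** There are integers $r_0,\dots,r_n\geq0$ such that
$$\sum_i\dim K^i\,s^i=\sum_{m=0}^nr_m\,(s+2+s^{-1})^m.$$
Here $r_0$ is the rank, $r_1$ is the charge, and $r_{m+1}\le r_m^4$ for $m\geq1$. Hence, for fixed $n$, the instantons of given rank and charge are the orbits of compact groups on finitely many finite-dimensional semi-algebraic sets.

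**Proof:** Let $r_m$ be the rank of the $m$-th derived instanton. The formula follows from (6.1). Also $r_{m+1}$ is the charge of the $m$-th derived instanton. So it suffices to prove the inequality for $m=1$, with $n\geq2$ and $k=r_1>0$.

In a regular quadruple, the images of $\gamma$ under words of length less than $k$ in $B_1,B_2$ span $\mathbb C^k$. Indeed, their span is invariant under $B_1$ and $B_2$, and these operators commute on the quotient. If the quotient were non-zero, a common eigenfunctional on it would contradict the surjectivity of $\beta$.

So $\mathcal E'(k)$ is generated over $\Omega$ by global sections. On a general plane it is a bundle generated outside a finite set, and hence it is nef. Nef bundles on a surface satisfy $c_2\le c_1^2$. Therefore
$$r_2=c_2(\mathcal E')\le c_2(\mathcal E'(k))\le k^4.$$
Only finitely many dimension vectors remain. The conditions in Definitions 2.1 and 2.2 are semi-algebraic. ∎

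Finally, consider ADHM data with $K^i=0$ for $|i|\ge2$. Put $\alpha(v)=d(v)|_{K^{-1}}$, and identify $K^{-1}$ with $K^1$ by $L$. Then (2.3) says that the second map of the complex is $\alpha(jv)^*$. Equation (2.2) only normalizes the metric on $K^{-1}$. These are the monads of [CGK]. We call an instanton **of CGK type** if it comes from such a datum with $\alpha(v)$ injective over all of $\mathbb H^n$. The datum is not required to be minimal.

**Corollary 8.3.** A smooth instanton of Euclidean growth on $\mathbb H^n$, $n\geq2$, is of CGK type if and only if $r_2=0$. For every $n$ there are smooth instantons of Euclidean growth with $K^n\neq0$.

**Proof:** If $r_2=0$, the minimal datum has three terms by Corollary 8.2. It is non-degenerate over $\mathbb H^n$ by Theorem 2.1.

Conversely, let $K$ now be any three-term datum with $\Sigma(K)\subset P_\infty$. Suppose first that $\Sigma(K)=P_\infty$. Then $[v]\mapsto\ker\alpha(v)$ is a rational map from $P_\infty$ to a Grassmannian. By Lemma 2.1 it is defined and constant along a general twistor line. Hence it is constant. Let $R\neq0$ be its value.

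The subspace $R+d(e_0)R+d(je_0)R+LR$ is stable under all $d(v)$ and under $L^*$. By (2.3), it is an orthogonal direct summand. It has no cohomology outside $P_\infty$. So we can remove it without changing the instanton.

We may therefore assume that $\Sigma(K)\neq P_\infty$. Being a union of twistor lines, $\Sigma(K)$ then contains no hypersurface of $P_\infty$. It has codimension at least 4 in $P$. So $K$ is minimal, and $r_2=0$.

For the last claim, take instantons $E_1,\dots,E_n$ of positive charge on $\mathbb HP^1$. Let $E=E_1\boxtimes\dots\boxtimes E_n$ on $\mathbb H^n$. Let $K$ be the graded tensor product of their monads, where the $m$-th factor uses the variables $(z_0,w_0,z_m,w_m)$.

The $m$-th factor has cohomology outside degree 0 only where these four variables vanish. By the Künneth formula, $\Sigma_i(K)$ is empty or has codimension at least $2|i|+2$, for each $i\neq0$. So $K$ is the model of $E$. The dimension of $K^n$ is the product of the charges. ∎
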